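\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[a4paper, total={6in,9in}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remarks}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cc}{{\mathsf c}}
\newcommand{\yy}{{\mathsf y}}
\newcommand{\nn}{{\mathsf n}}
\newcommand{\qq}{{\mathfrak q}}
\renewcommand{\d}{{\mathrm d}}

\title{\sc Diffusion Limit for Solitons in the Korteweg-de Vries Equation with Multiplicative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak-noise limit of the Korteweg-de Vries (KdV) equation with spatially homogeneous multiplicative noise. The initial condition is an arbitrary function in $H^1(\R)$, and the length of the time interval is an arbitrary multiple of the inverse noise variance. We show that the solitons contained in the initial condition turn into independent diffusions with explicit coefficients. The remainder tends to zero in the supremum norm, although its energy does not, and its phase-space density solves a linear transport equation with point sources at the solitons. In particular, a single soliton keeps its shape while the noise changes its amplitude by an arbitrary factor. Earlier stability results for this equation end when the solution leaves a small energy neighborhood of the family of single solitons.
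\end{abstract}

\section{Introduction}

This paper concerns the stochastic Korteweg-de Vries equation
\begin{align}\label{eqn:skdv}
\d u=-(\partial_x^3u+2u\partial_xu)\,\d t+\epsilon f(\epsilon t)u\,\d t+\sqrt{\epsilon}\,u\,\d W_t,\qquad u(0)=u_*,
\end{align}
for a real-valued process $u$ on the line. The It\^o noise $W$ is white in time and has a spatial covariance $q(x-y)$, where $q(x)=\int_\R e^{i\xi x}\qq(\xi)\,\d\xi$ is integrable. The deterministic forcing $f$ may be zero. Both perturbations need a time of order $1/\epsilon$ to change the energy appreciably. Our aim is to identify the limit of
\[u^\epsilon(\tau)=u(\tau/\epsilon),\qquad 0\le\tau\le T,\]
as $\epsilon\downarrow0$, for every $T>0$ and every $u_*\in H^1$.

For $\epsilon=0$, equation \eqref{eqn:skdv} has the solitons $\phi_c(x-ct)$, where
\[\phi_c(x)=\tfrac{3c}{2}\operatorname{sech}^2(\sqrt c\,x/2),\qquad c>0.\]
The solitons contained in a general state $u\in H^1$ can be read off from the Lax operator $H_u=-\partial_x^2-u/3$, whose spectrum is invariant under the KdV flow. We denote its negative eigenvalues by $-c_j[u]/4$, with $c_1[u]>c_2[u]>\dots$, and its real normalized eigenfunctions by $\psi_j[u]$. There may be none, finitely many or infinitely many. For $u=\phi_c$ there is exactly one, with $c_1=c$ and $\phi_c=6\sqrt c\,\psi_1^2$. We therefore call
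\[v[u]=u-6\sum_j\sqrt{c_j[u]}\,\psi_j[u]^2\]
the \emph{radiation} in $u$. It vanishes on multi-solitons, also during their collisions. The energy splits as
\begin{align}\label{eqn:split}
\|u\|_{L^2}^2=6\sum_jc_j[u]^{3/2}+\int_\R\nn[u](\xi)\,\d\xi,
\end{align}
where $\nn[u]\ge0$ is the conserved frequency spectrum of the radiation; see Lemma \ref{lem:trace}.

In the limit, each soliton of $u_*$ will be described by an amplitude $\cc_j$ and a position $\yy_j$ on the scale $y=\epsilon x$. These solve
\begin{align}\label{eqn:sde}
\d\cc_j=\big(\tfrac43f(\tau)\cc_j+b(\cc_j)\big)\d\tau+a(\cc_j)\,\d B_j,\quad \d\yy_j=\cc_j\,\d\tau,\quad (\cc_j,\yy_j)(0)=(c_j[u_*],0),
\end{align}
with \emph{independent} Brownian motions $B_j$ and coefficients
\begin{align*}
a(c)^2&=\frac{4}{81c}\iint q(x-x')\phi_c^2(x)\phi_c^2(x')\,\d x\,\d x',\\
b(c)&=\frac{1}{81c^2}\iint q(x-x')\phi_c^2(x)\phi_c^2(x')\Big(e^{\sqrt c\min(x,x')}+e^{-\sqrt c\max(x,x')}-\sqrt c\,|x-x'|\Big)\d x\,\d x'.
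\end{align*}
The radiation will be described by the measure $\nn_\tau(\d y,\d\xi)$ that solves
\begin{align}\label{eqn:kinetic}
\partial_\tau\nn-3\xi^2\partial_y\nn=2f(\tau)\nn+\qq*_\xi\nn+\sum_j\delta_{\yy_j(\tau)}(y)\Sigma_{\cc_j(\tau)}(\xi),\qquad \nn_0=\delta_0(y)\,\nn[u_*](\xi).
\end{align}
Here the emission rate of a soliton is
\[\Sigma_c(\xi)=\frac1{2\pi}\int\qq(\eta)\Big|\int e^{i\eta x}\phi_c(x)\chi_c(x,\xi)\,\d x\Big|^2\d\eta,\quad \chi_c=e^{i\xi x}\Big(\frac{\xi+i\sqrt c\tanh(\sqrt c\,x/2)}{\xi+i\sqrt c}\Big)^2.\]

\subsection*{Stochastic stability}

De Bouard and Debussche \cite{dBD09} proved that the solution starting from a soliton stays $H^1$-close to the soliton family for times that are small compared to $1/\epsilon$. The amplitude barely changes in this regime. Westdorp and Hupkes studied large random amplitude changes formally and numerically in \cite{WH24}, and treated large changes due to deterministic forcing rigorously in \cite{WHamp}, using the weighted spaces of Pego and Weinstein \cite{PW}. In \cite{WHstoch} they allowed both perturbations, for times that are small compared to $1/(\epsilon\log(1/\epsilon))$. They expect that, for pure noise, every multiple of $1/\epsilon$ can be reached, and they single out a bound on the supremum norm of the remainder as the missing ingredient.

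The closest result to ours is due to Holmer and Zhang \cite{HZ}. For one soliton and $f=0$, they measure the amplitude by the Lax eigenvalue and compare it, with explicit rates, to a closed SDE. As in \eqref{eqn:sde}, the amplitude coefficients are the It\^o drift and variance of that eigenvalue at the soliton. Their comparison stops when the amplitude leaves a small interval or the remainder leaves a small ball in $H^1$. With probability tending to one, it covers times $o(1/\epsilon)$.

Our main theorem removes the smallness conditions on the time, the amplitude change, the remainder and the initial condition. It also identifies the remainder. The hypotheses S1 on the noise are those of \cite{dBD09} and are listed in Section \ref{sec:prelim}.

\begin{theorem}[See Section \ref{sec:proof}]\label{thm:main}
Assume S1, so that $u_*\in H^1$ and $T>0$ are arbitrary. Every sequence $\epsilon\downarrow0$ has a subsequence along which the processes $u^\epsilon$ and the solution of \eqref{eqn:sde}--\eqref{eqn:kinetic} can be realized on one probability space, in such a way that the following hold almost surely.
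\begin{enumerate}
\item For all $F\in C_c(0,\infty)$ and $\theta\in C_b(\R)$ we have, uniformly in $\tau\in[0,T]$,
\[\sum_jF\big(c_j[u^\epsilon(\tau)]\big)\int\theta(\epsilon x)\,\psi_j[u^\epsilon(\tau)]^2\,\d x\ \to\ \sum_jF\big(\cc_j(\tau)\big)\theta\big(\yy_j(\tau)\big).\]
\item For every $\tau_0\in(0,T]$ we have
\[\sup_{\tau_0\le\tau\le T}\big\|v[u^\epsilon(\tau)]\big\|_{L^\infty}\to0.\]
If $\nn[u_*]=0$, then this also holds for $\tau_0=0$.
\item For almost every $\tau$, there are finite index sets $\mathcal J^\epsilon$ and points $x_j^\epsilon$ such that
\[\Big\|u^\epsilon(\tau)-\sum_{j\in\mathcal J^\epsilon}\phi_{\cc_j(\tau)}(\cdot-x_j^\epsilon)\Big\|_{L^\infty}+\sum_{j\in\mathcal J^\epsilon}|\epsilon x_j^\epsilon-\yy_j(\tau)|\to0.\]
\item For almost every $\tau$, all $\theta\in C_c(\R)$ and all even $h\in C_b(\R)$ we have, with $D=-i\partial_x$,
\[\big\langle\theta(\epsilon\,\cdot)u^\epsilon(\tau),h(D)u^\epsilon(\tau)\big\rangle\to\sum_j\theta(\yy_j(\tau))\big\langle\phi_{\cc_j(\tau)},h(D)\phi_{\cc_j(\tau)}\big\rangle+\iint\theta(y)h(\xi)\,\d\nn_\tau.\]
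For $h\equiv1$, the convergence is uniform in $\tau\in[0,T]$.
\end{enumerate}
\end{theorem}

For a single soliton, this gives the control in the supremum norm that is asked for in \cite{WHstoch}.

\begin{corollary}\label{cor:single}
Assume S1 with $u_*=\phi_{c_*}$. With probability tending to one, the amplitude $c^\epsilon(\tau)=c_1[u^\epsilon(\tau)]$ and the median $x^\epsilon(\tau)$ of the density $\psi_1[u^\epsilon(\tau)]^2$ are defined on all of $[0,T]$. As $\epsilon\downarrow0$, we have
\[\sup_{0\le\tau\le T}\big\|u^\epsilon(\tau,\cdot+x^\epsilon(\tau))-\phi_{c^\epsilon(\tau)}\big\|_{L^\infty}\to0\]
in probability, and $(c^\epsilon,\epsilon x^\epsilon)$ converges in law to $(\cc_1,\yy_1)$ in $C([0,T];\R^2)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The law of the limit does not depend on the subsequence. Hence the amplitudes $c_j[u^\epsilon]$ converge in law, as $\epsilon\downarrow 0$, to the decreasing rearrangement of the $\cc_j$, where both lists are padded with zeros. No soliton is destroyed, and any soliton created by the noise has vanishing amplitude. Amplitudes may cross and solitons may collide.
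\item The supremum norm in Corollary \ref{cor:single} cannot be replaced by the $L^2$-norm. Indeed, $\Sigma_c>0$, so that $\nn_\tau\neq0$ for every $\tau>0$.
\item We obtain no convergence rates, and no bounds in the exponentially weighted spaces used in \cite{WHstoch,HZ}. Space-time white noise is not covered by S1.
\end{enumerate}
\end{remark}

Perturbation theory for the scattering data of KdV solitons goes back to Karpman and Maslov \cite{KM}. Garnier \cite{Garnier} combined it with diffusion approximation to derive effective equations for one soliton and its radiation under several random perturbations. On the circle, Kuksin and Piatnitski \cite{KP} proved an averaging theorem for the KdV equation with viscosity and additive noise. There the average is taken over invariant tori, whereas on the line we rely on dispersion.

\subsection*{Approach}

Since the remainder is not small in any energy space, we do not linearize. Instead, we apply It\^o's formula to conserved densities built from the diagonal Green's function of $H_u$, in the spirit of Killip and Vi\c san \cite{KV}. The resulting equations are not closed. They do close in the limit if, at most times, the solution resembles a soliton or the zero function near every point.

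The main step is to prove this for the KdV flow \emph{uniformly on balls in $H^1$}. Uniformity is needed because we know nothing about $u^\epsilon(\tau)$ except its norm. Asymptotic results for decaying data such as \cite{ES} do not provide it, and reversibility shows that it can only hold in a time average. We use two monotonicity formulas. The first shows that distinct eigenfunctions of $H_u$ separate. The second shows that solutions without solitons disperse. For the latter we use the Miura--Gardner transform \cite{MGK}, known as a stability tool from \cite{MV}, and localize Tao's monotonicity formula for defocusing equations \cite{Tao}, as Dodson did in \cite{Dodson}.

The solitons then solve a measure-valued martingale problem. We identify its solution by the duality argument of Konarovskyi, Lehmann and von Renesse \cite{KLR}. Finally, the transport equation \eqref{eqn:kinetic} upgrades the time-averaged information to a uniform bound. If the radiation refocused at some time, its energy distribution on the scale $y=\epsilon x$ would have an atom, and \eqref{eqn:kinetic} does not produce atoms.

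\subsection*{Outline}

Section \ref{sec:prelim} contains the setting and some compactness tools. We derive the evolution of the conserved densities in Section \ref{sec:densities} and prove the time-averaged decomposition in Section \ref{sec:dispersion}. The limits \eqref{eqn:sde} and \eqref{eqn:kinetic} are identified in Sections \ref{sec:diffusion} and \ref{sec:transport}. In Section \ref{sec:proof} we combine these results. The scattering theory that we need is collected in Appendix \ref{app:trace}.

\section{Preliminaries}\label{sec:prelim}

The following setting is in force throughout the paper.
\begin{itemize}
\item[\textbf{S1}] \textit{We have $T>0$, a real function $u_*\in H^1$ and a continuous function $f:\R^+\to\R$. The noise is $W_t=\sum_mg_m\beta_m(t)$, where the $\beta_m$ are independent Brownian motions and the $g_m$ are the convolutions of a real orthonormal basis of $L^2$ with a fixed nonzero real kernel in $H^1\cap L^1$.}
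\end{itemize}
Thus $\sum_mg_m(x)g_m(y)=q(x-y)$ with $q\in L^1\cap C_b^2$, and $\qq\ge0$ is even and integrable. We write $\theta_\epsilon(x)=\theta(\epsilon x)$ and $\theta'_\epsilon=(\theta')_\epsilon$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, $\B_R$ is the closed ball of radius $R$ in real $H^1$, and $\rightharpoonup$ denotes weak convergence in $H^1$, which implies locally uniform convergence.

For $f=0$, equation \eqref{eqn:skdv} has a unique global solution with continuous paths in $H^1$ \cite{dBD07}, and It\^o's formula applies to the KdV invariants
\[\mathcal N[u]=\int u^2\,\d x,\qquad\mathcal H[u]=\int\tfrac12u_x^2-\tfrac13u^3\,\d x;\]
see \cite[Lemma 2.2]{dBD09}. The bounded linear term containing $f$ does not affect these results; cf.\ \cite[Lemma 2.1]{WHstoch}. We define the energy distribution $\nu^\epsilon_\tau$ by $\langle\nu^\epsilon_\tau,\theta\rangle=\int\theta_\epsilon\,u^\epsilon(\tau)^2\,\d x$.

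\begin{lemma}\label{lem:apriori}
For $\epsilon\in(0,1]$, the random variables $\sup_{\tau\le T}\|u^\epsilon(\tau)\|_{H^1}$ are tight. The processes $\nu^\epsilon$ are tight in the space of weakly continuous paths of finite measures on $\R$.
\end{lemma}
\begin{proof}
In the time $\tau$, the process $\mathcal N$ has drift $(2f+q(0))\mathcal N$, and its quadratic variation grows at a rate of at most $4q(0)\mathcal N^2$. The drift of $\mathcal H$ is
\[\big(f+\tfrac12q(0)\big)\|u_x\|_{L^2}^2-\tfrac12q''(0)\mathcal N-\big(f+q(0)\big)\int u^3\,\d x.\]
Since $|\int u^3|\le\mathcal N^{5/4}\|u_x\|_{L^2}^{1/2}$, the functional $\mathcal E=\mathcal H+C_0(1+\mathcal N)^2$ controls $\|u\|_{H^1}^2+\mathcal N^2+|\int u^3|$ if $C_0$ is large. Hence $e^{-C\tau}\mathcal E$ is a positive supermartingale for some $C$ independent of $\epsilon$. The maximal inequality gives the first claim.

For smooth bounded $\theta$ with bounded derivatives, we have
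\[\d\langle\nu^\epsilon,\theta\rangle=\int\theta'_\epsilon\big(\tfrac43u^3-3u_x^2\big)+\big(\epsilon^2\theta'''_\epsilon+(2f+q(0))\theta_\epsilon\big)u^2\,\d x\,\d\tau+2\sum_m\langle\theta_\epsilon u^2,g_m\rangle\,\d\beta_m,\]
where the $\beta_m$ now denote the rescaled Brownian motions. To justify this, apply It\^o's formula to a mollification $\varrho*u$. It has the KdV drift up to the error $\partial_x\big((\varrho*u)^2-\varrho*u^2\big)$, which tends to zero boundedly in $L^2$ as $\varrho\to\delta_0$, because $H^1$ is an algebra.

Until $u^\epsilon$ leaves $\B_R$, all coefficients above are bounded, so each $\langle\nu^\epsilon,\theta\rangle$ is tight. Now let $0\le\theta\le1$ vanish on $[-L,L]$ and equal one outside $[-2L,2L]$, with derivatives of size $O(1/L)$. Then the stopped process $e^{-C_R\tau}(\langle\nu^\epsilon_\tau,\theta\rangle+1/L)$ is a positive supermartingale. Its initial value tends to zero as $L\to\infty$, uniformly in $\epsilon$. This gives compact containment, and the second claim follows.
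\end{proof}

For $z\notin\R$, we write $k=\sqrt{-z}$ with $\operatorname{Re}k>0$. Let $G=(H_u-z)^{-1}$ and $G_0=(H_0-z)^{-1}$, and use the same symbols for their kernels. We put
\[e_z[u](x)=(G_0uGuG_0)(x,x),\qquad E_z(c)=\frac{9c^{3/2}}{2k^3(4k^2-c)},\qquad h_z(\xi)=\frac{\xi^2+12k^2}{4k^3(\xi^2+4k^2)^2}.\]

\begin{lemma}[See Appendix \ref{app:trace}]\label{lem:trace}
The functions $h_z$ span a dense subspace of the even functions in $C_0(\R)$. For each $u\in H^1$, there is a unique even function $0\le\nn[u]\in L^1$ such that
\begin{align}\label{eqn:trace}
\int e_z[u]\,\d x=\sum_jE_z(c_j[u])+\int h_z\,\nn[u]\,\d\xi,\qquad z\notin\R.
\end{align}
Moreover, \eqref{eqn:split} holds and $\|v[u]\|_{L^2}^2\le\int\nn[u]\,\d\xi$.
\end{lemma}

\subsection*{Profiles}

We use the profile decomposition in the following form. The remainder is measured in $L^p$ with $2<p<\infty$ in the cited papers, and the case $p=\infty$ follows by interpolation.

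\begin{lemma}[\cite{Gerard,HK}]\label{lem:profiles}
Every sequence in $\B_R$ has a subsequence $u_n$ for which there are at most countably many nonzero profiles $U^i\in\B_R$ and points $x_n^i$ with the following properties. We have $|x_n^i-x_n^{l}|\to\infty$ for $i\ne l$, $u_n(\cdot+x_n^i)\rightharpoonup U^i$, $\sum_i\|U^i\|_{L^2}^2\le R^2$ and
\[\lim_{I\to\infty}\limsup_{n\to\infty}\Big\|u_n-\sum_{i\le I}U^i(\cdot-x_n^i)\Big\|_{L^\infty}=0.\]
\end{lemma}

In particular, every weak limit point of translates of $u_n$ is zero or a translate of some $U^i$. Let $\mathcal S$ consist of the zero function and all translates of all $\phi_c$. This set is weakly sequentially closed, and it contains every $H^1$-function that is a locally uniform limit of its elements. We measure the local distance to $\mathcal S$ by
\[\Delta(u)=\sup_{y\in\R}\ \inf_{\phi\in\mathcal S}\big\|e^{-|\cdot-y|}(u-\phi)\big\|_{L^\infty}.\]
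The functional $\Delta$ is $1$-Lipschitz in $L^\infty$ and $\Delta(u)\le\|u\|_{L^\infty}$. The weighted norm turns weak convergence into strong convergence. Hence, in the setting of Lemma \ref{lem:profiles},
\begin{align}\label{eqn:Deltaprofiles}
\lim_{n\to\infty}\Delta(u_n)=\sup_i\Delta(U^i),
\end{align}
and this limit is zero precisely if all profiles are solitons.

Let $\Phi_t$ be the KdV flow on $H^1$. It is jointly continuous and preserves $\mathcal N$, $\mathcal H$ and the Schwartz class \cite{KPV}. Distributional solutions in $L^\infty_tH^1_x$ are unique \cite{Zhou}. We define the \emph{defect} of a path $u\in C([0,t_1];H^1)$ as
\[\sup_{0\le t\le t_1}\Big\|u(t)-u(0)+\int_0^t\partial_x^3u+\partial_x(u^2)\,\d s\Big\|_{L^2}.\]

\begin{lemma}\label{lem:weak}
Let $u_n$ be paths in $\B_R$ whose defects tend to zero. If $u_n(0)\rightharpoonup U$, then $u_n(t)\rightharpoonup\Phi_tU$ for every $t\in[0,t_1]$.
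\end{lemma}
\begin{proof}
Up to vanishing errors, the paths are uniformly Lipschitz in $H^{-2}$. Hence every subsequence has a further subsequence that converges weakly, and thus locally uniformly, at each time. The limit is a distributional KdV solution in $L_t^\infty H_x^1$ with initial value $U$, and uniqueness applies.
\end{proof}

\section{Conserved densities}\label{sec:densities}

Here we derive the stochastic evolution of localized KdV invariants, and we compute the coefficients on linear waves and on solitons.

A \emph{density} is a translation-equivariant map $e:H^1\to C(\R;\mathbb C)$ such that $u_n\rightharpoonup U$ implies $e[u_n]\to e[U]$ pointwise. We call it \emph{cubic} if for each $R$ there is a finite measure $\omega$ with
\[|e[u]|\le\omega*|u|^3,\qquad u\in\B_R.\]
We say that $e$ has \emph{symbol} $h$ if it differs by a cubic density from $\iint u(x+y)u(x+y')\,\Lambda(\d y,\d y')$, where $\Lambda$ is a finite complex measure and $h(\xi)=\iint\cos(\xi(y-y'))\,\d\Lambda$. The integral of this quadratic part over $x$ is $\langle u,h(D)u\rangle$. Cubic densities have symbol zero. The \emph{soliton value} of $e$ is the function $E(c)=\int e[\phi_c]\,\d x$.

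Our \emph{conserved densities} are $e_z$ with $z\notin\R$, and
\[\rho_F[u]=\sum_jF(c_j[u])\,\psi_j[u]^2,\qquad F\in C_c^\infty(0,\infty).\]

\begin{proposition}\label{prop:ito}
Let $e,\tilde e$ be conserved densities and $\theta,\tilde\theta\in C_c^\infty(\R)$. There are densities $J^e,D^e,I^e,Q^{e,\tilde e}$ and continuous local martingales $M^\epsilon_{\theta,e}$ such that, along $u^\epsilon$,
\begin{align}
\d\int\theta_\epsilon e\,\d x&=\Big(\int\theta_\epsilon'J^e+\theta_\epsilon(fD^e+I^e)\,\d x+o(1)\Big)\d\tau+\d M^\epsilon_{\theta,e},\label{eqn:ito}\\
\d[M^\epsilon_{\theta,e},M^\epsilon_{\tilde\theta,\tilde e}]&=\Big(\int\theta_\epsilon\tilde\theta_\epsilon\,Q^{e,\tilde e}\,\d x+o(1)\Big)\d\tau.\label{eqn:bracket}
\end{align}
The terms $o(1)$ tend to zero as $\epsilon\downarrow0$, uniformly on each $\B_R$. Put $(h,E)=(h_z,E_z)$ if $e=e_z$, and $(h,E)=(0,F)$ if $e=\rho_F$. Then we have the following table, in which the densities with symbol zero are cubic.
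\[\begin{array}{l|ccccc}
\text{density}&e&J^e&D^e&I^e&Q^{e,\tilde e}\\\hline
\text{symbol}&h&-3\xi^2h&2h&\qq*h&0\\
\text{soliton value}&E&cE&\frac43cE'&bE'+\frac12a^2E''+\int h\Sigma_c\,\d\xi&a^2E'\tilde E'
\end{array}\]
\end{proposition}

The last row rests on the following expansion, which records how a perturbation of a soliton is divided between amplitude and radiation.

\begin{lemma}[See Appendix \ref{app:trace}]\label{lem:expansion}
Let $\zeta\in H^1$ be real and exponentially decaying, and write $c(s)=c_1[\phi_c+s\zeta]$. For every conserved density we have, as $s\to0$,
\begin{align}\label{eqn:expansion}
\int e[\phi_c+s\zeta]\,\d x=E(c(s))+\frac{s^2}{2\pi}\int h(\xi)\big|\langle\zeta,\chi_c(\cdot,\xi)\rangle\big|^2\d\xi+o(s^2).
\end{align}
Writing $K_c(x,x')=e^{\sqrt c\min(x,x')}+e^{-\sqrt c\max(x,x')}-\sqrt c\,|x-x'|$, we furthermore have
\begin{align}\label{eqn:cexpansion}
c(s)=c+\frac{2s}{9\sqrt c}\langle\zeta,\phi_c\rangle+\frac{s^2}{81c^2}\iint K_c(x,x')(\zeta\phi_c)(x)(\zeta\phi_c)(x')\,\d x\,\d x'+O(s^3).
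\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:ito}]
\emph{Step 1: formulas for $e=e_z$.} Along smooth KdV solutions, the diagonal Green's function $g(x)=G(x,x)$ satisfies
\begin{align}\label{eqn:gflow}
\partial_tg=\partial_x(2g_{xx}+2ug+12zg).
\end{align}
For large negative $z$, this combines the identities $g_t=(2V+4z)g_x-2V_xg$ and $g_{xxx}=4(V-z)g_x+2V_xg$ of \cite[Sections 2--3]{KV}, where $V=-u/3$. It extends to other $z$ by analyticity. The resolvent identity gives
\[e_z=9\big(g-\tfrac1{2k}\big)-3(G_0uG_0)(x,x),\qquad (G_0uG_0)(x,x)=k^{-1}(4k^2-\partial_x^2)^{-1}u.\]
When we differentiate in time, the terms that are linear in $u$ cancel. We are left with
\begin{align}\label{eqn:eflow}
\partial_te=2\partial_x^3e-\partial_xJ^e,\qquad J^e=-12ze-6u\,(G_0uG)(x,x)-3(G_0u^2G_0)(x,x).
\end{align}
The derivatives with respect to $u$ satisfy
\[e'[u](ug_m)=\int P^e(x,y)g_m(y)\,\d y,\qquad \tfrac12\sum_me''[u](ug_m,ug_m)=I^e,\]
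where
\begin{align*}
P^e(x,y)&=(G_0uG)(x,y)\,\big(G(x,y)+G_0(x,y)\big)u(y),\\
I^e(x)&=\iint G(x,y)G(y,y')G(y',x)q(y-y')u(y)u(y')\,\d y\,\d y'.
\end{align*}
We define
\[D^e=\int P^e(x,y)\,\d y,\qquad Q^{e,\tilde e}=\iiint P^e(x,y)q(y-y')P^{\tilde e}(x',y')\,\d y\,\d y'\,\d x'.\]

\emph{Step 2: symbols.} For $u\in\B_R$ and bounded $z$, the operator $G:H^{-1}\to H^1$ has norm at most $C/|\operatorname{Im}z|$. Conjugating $H_u$ with $e^{\alpha x}$ for $|\alpha|\ll|\operatorname{Im}z|$ and summing a Neumann series yields the Combes--Thomas bound
\begin{align}\label{eqn:CT}
|G(x,y)|+|G_0(x,y)|\le C|\operatorname{Im}z|^{-1}e^{-|\operatorname{Im}z||x-y|/C}.
\end{align}
By the resolvent identity and dominated convergence, $G(x,y)$ is continuous under weak convergence of $u$. Hence all the expressions in Step 1 that depend only on $x$ are densities.

Each of their terms is an integral of a product of at least two factors $u$ and of kernels $G$, $G_0$, $q$. These kernels are bounded by integrable and bounded functions of the difference of their arguments, and they connect every integration variable to $x$. If there are at least three factors $u$, we estimate three of them by $|u_1u_2u_3|\le\frac13\sum|u_i|^3$ and the others in $L^\infty$. This shows that the term is cubic, with a measure $\omega$ whose mass is bounded by a power of $1/|\operatorname{Im}z|$. If there are two factors $u$, we substitute $G=G_0+\frac13G_0uG$. The term is then a quadratic expression that involves only $G_0$, plus cubic terms.

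The symbol of $e_z$ follows from
\[\operatorname{tr}(G_0uG_0uG_0)=\tfrac12\partial_z\operatorname{tr}\big((G_0u)^2\big)=\partial_z\Big\langle u,\frac{1}{2k(D^2+4k^2)}u\Big\rangle=\langle u,h_z(D)u\rangle.\]
The symbol of $J^e$ is
\[12k^2h_z-\frac{6}{k(\xi^2+4k^2)}-\frac3{4k^3}=-3\xi^2h_z.\]
The density $D^e=e'[u]u$ has symbol $2h_z$. The quadratic part of $\int I^e\,\d x$ is $\sum_m\langle ug_m,h_z(D)ug_m\rangle$, which equals $\langle u,(\qq*h_z)(D)u\rangle$.

\emph{Step 3: the case $e=\rho_F$.} Let $\tilde F$ be an almost analytic extension of $\lambda\mapsto F(-4\lambda)$ with compact support in $\operatorname{Re}z<0$, so that $\bar\partial\tilde F$ vanishes to infinite order on $\R$. The Helffer--Sj\"ostrand formula \cite{Davies} states that $F(-4H_u)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde F\,G\,\d^2z$. Expressions that involve only $G_0$ are holomorphic in $\operatorname{Re}z<0$ and integrate to zero. Consequently
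\[\rho_F=\frac1{9\pi}\int_{\mathbb C}\bar\partial\tilde F(z)\,e_z\,\d^2z.\]
We define $J^{\rho_F}$, $P^{\rho_F}$ and $I^{\rho_F}$ by the same superposition. The quadratic parts again integrate to zero, and the bounds of Step 2 show that all resulting densities are cubic.

\emph{Step 4: It\^o's formula.} The functional $\int\theta_\epsilon e_z\,\d x=\operatorname{tr}(\theta_\epsilon G_0uGuG_0)$ is smooth on real $L^2$, because $G_0u$ is Hilbert--Schmidt. On balls, its derivatives are bounded by powers of $1/|\operatorname{Im}z|$. Hence $\int\theta_\epsilon\rho_F\,\d x$ is smooth as well. We mollify as in Lemma \ref{lem:apriori}, a device also used in \cite{HZ}, and apply \eqref{eqn:eflow}. This gives \eqref{eqn:ito} with error term $-2\epsilon^2\int\theta_\epsilon'''e\,\d x$ and
\[\d M^\epsilon_{\theta,e}=\sum_m\iint\theta_\epsilon(x)P^e(x,y)g_m(y)\,\d x\,\d y\,\d\beta_m.\]
We arrive at \eqref{eqn:bracket} by replacing $\tilde\theta_\epsilon(x')$ with $\tilde\theta_\epsilon(x)$ in the covariation. By \eqref{eqn:CT}, $q\in L^1$ and dominated convergence, the error is $o(1)$ uniformly on $\B_R$.

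\emph{Step 5: soliton values.} For the traveling wave $\phi_c$, equation \eqref{eqn:eflow} gives $J^e=ce+2e_{xx}$, whose integral is $cE$. For $D^e$, we apply Lemma \ref{lem:expansion} with $\zeta=\phi_c$ and use $\|\phi_c\|_{L^2}^2=6c^{3/2}$. For $I^e$ and $Q^{e,\tilde e}$, we take $\zeta=\phi_cg_m$ and sum over $m$.
\end{proof}

We note that $c_j[u]$ and $\sum_j\psi_j[u]^2(x)$ are bounded on $\B_R$. Indeed, for $\lambda=1+\|u\|_{L^\infty}/3$ this sum is at most $\lambda(H_u+\lambda)^{-1}(x,x)\le\lambda/2$. By uniform approximation, $\rho_F$ is therefore a density for every $F\in C[0,\infty)$ with $F(0)=0$. In particular, \emph{the radiation $v$ is a density}.

To close this section, we show that cubic densities only see the profiles of a sequence. Define the Radon measure $\mu^\epsilon[u]$ on $(0,\infty)\times\R$ by
\[\big\langle\mu^\epsilon[u],F(c)\theta(y)\big\rangle=\int\theta_\epsilon\,\rho_F[u]\,\d x.\]

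\begin{lemma}\label{lem:additive}
Let $u_n\in\B_R$, $\epsilon_n\to0$ and $\theta\in C_c(\R)$, and put $\theta(\pm\infty)=0$.
\begin{enumerate}
\item Suppose that $u_n$ has profiles $U^i$ with $\epsilon_nx_n^i\to y^i\in[-\infty,\infty]$. Then every cubic density satisfies $\int\theta_{\epsilon_n}e[u_n]\,\d x\to\sum_i\theta(y^i)\int e[U^i]\,\d x$. In particular, we have the vague convergence
\[\mu^{\epsilon_n}[u_n]\to\sum_{i:\,y^i\in\R}\ \sum_j\delta_{(c_j[U^i],y^i)}.\]
\item Suppose that $\Delta(u_n)\to0$ and $\mu^{\epsilon_n}[u_n]\to\mu$ vaguely. If $e$ has symbol $h$ and soliton value $E$, then
\[\int\theta_{\epsilon_n}e[u_n]\,\d x-\langle\theta_{\epsilon_n}u_n,h(D)u_n\rangle\to\Big\langle\mu,\theta(y)\big(E(c)-\langle\phi_c,h(D)\phi_c\rangle\big)\Big\rangle.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega_L$ be the $L$-neighborhood of $\{x_n^1,\dots,x_n^I\}$. On this set we apply dominated convergence. The contribution of its complement is bounded by a constant times
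\[\omega(\R)\,R^2\sup_{x\notin\Omega_{L/2}}|u_n(x)|+R^3\,\omega\big(\{|y|>L/2\}\big).\]
By Lemma \ref{lem:profiles}, this tends to zero as $n$, then $L$, and then $I$ tend to infinity. This proves the first claim of item 1, and $e=\rho_F$ gives the second.

For item 2, we may pass to a subsequence as in item 1. All profiles are solitons by \eqref{eqn:Deltaprofiles}, and $\mu$ lists the amplitudes and positions of those with $y^i\in\R$. We apply item 1 to the cubic part of $e$. Since $\theta$ is uniformly continuous, the quadratic part contributes $\langle\theta_{\epsilon_n}u_n,h(D)u_n\rangle+o(1)$.
\end{proof}

\section{Dispersion on average}\label{sec:dispersion}

The result of this section verifies the main hypothesis of item 2 in Lemma \ref{lem:additive} at most times.

\begin{proposition}\label{prop:average}
As $\epsilon\downarrow0$, we have $\int_0^T\Delta(u^\epsilon(\tau))\,\d\tau\to0$ in probability.
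\end{proposition}

The preparations for its proof are deterministic. We first measure the overlap between eigenfunctions by
\[\Gamma[u]=\sum_{j,l}(c_jc_l)^{3/2}(c_j-c_l)^2\int\psi_j^2\psi_l^2\,\d x=2\int\rho_{c^{3/2}}\,\rho_{c^{7/2}}-\rho_{c^{5/2}}^2\,\d x.\]
The last integrand is a nonnegative density, so $\Gamma$ is weakly lower semicontinuous by Fatou's lemma. Since eigenfunctions have isolated zeros, $\Gamma[u]=0$ holds precisely if $H_u$ has at most one negative eigenvalue.

\begin{lemma}\label{lem:separate}
For all $u\in\B_R$, we have $\int_0^\infty\Gamma[\Phi_tu]\,\d t\le C_R$.
\end{lemma}
\begin{proof}
By lower semicontinuity, it suffices to consider Schwartz solutions. Taking residues in \eqref{eqn:gflow} gives $\partial_t\psi_j^2=\partial_x(2\partial_x^2+2u-3c_j)\psi_j^2$. The operator $2\partial_x^2+2u$ is symmetric, and hence
\[\frac{\d}{\d t}\iint_{x<y}\psi_j^2(x)\psi_l^2(y)\,\d x\,\d y=3(c_l-c_j)\int\psi_j^2\psi_l^2\,\d x.\]
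The double integral takes values in $[0,1]$. Therefore $\int_0^\infty\Gamma\,\d t\le\frac13\sum_{j,l}(c_jc_l)^{3/2}|c_j-c_l|$, which is bounded on $\B_R$ by \eqref{eqn:split}.
\end{proof}

Next, we show that a solution disperses if all its solitons are small. The solution itself may be large.

\begin{lemma}\label{lem:morawetz}
Let $\delta\in(0,1]$, and let $u$ be a Schwartz solution of the KdV equation that stays in $\B_R$ and satisfies $H_u\ge-\delta^2/4$. Then
\[\delta^3\int_0^{\delta^{-3}}\|u(t)\|_{L^\infty}^{30}\,\d t\le C_R\,\delta^{1/3}.\]
\end{lemma}
\begin{proof}
All constants below depend only on $R$. Put $V=-u/3$, and let $\psi$ solve $H_u\psi=-\delta^2\psi$ with $\psi\sim e^{\delta x}$ as $x\to-\infty$. Since $-\delta^2$ lies below the spectrum, $\psi$ is positive and $w=\psi_x/\psi-\delta$ is a Schwartz function. The Lax equation $\psi_t=(2V-4\delta^2)\psi_x-V_x\psi+4\delta^3\psi$ gives
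\[V=w_x+2\delta w+w^2,\qquad w_t=\Pi_x,\qquad\Pi=-w_{xx}+6\delta w^2+2w^3.\]

We need bounds on $w$ that are uniform in $\delta$. The trace formula gives $\delta\|w\|_{L^2}\le\|V\|_{L^2}$; see \eqref{eqn:wbound}. At an extremum of $w$ we have $w^2+2\delta w=V$. Furthermore, $\|V\|_{L^2}^2=\|w_x\|_{L^2}^2+\|2\delta w+w^2\|_{L^2}^2$ and $w_{xx}=V_x-2(\delta+w)w_x$. Together, these facts give
\begin{align}\label{eqn:wbounds}
\delta\|w\|_{L^2}+\|w\|_{L^\infty}+\|w^2\|_{L^2}+\|w_x\|_{H^1}\le C.
\end{align}

Write $p=w_x^2+w^4$, $r=ww_x$ and $A=-w_{xx}+w^3$, so that $wA=p-r_x$. A direct computation yields the conservation laws
\begin{align*}
\partial_t(w^2)&=\partial_xJ_1,&J_1&=3p-2r_x+8\delta w^3,\\
\partial_t(p+4\delta w^3)&=\partial_xJ_2,&J_2&=\Pi^2+2w_x\Pi_x=3A^2+6r^2+w^6+\partial_xr_1+\delta r_2,
\end{align*}
where $r_1=2w_x(\Pi-w^3)$ and $r_2=-24w^2w_{xx}+24w^5+36\delta w^4$. By \eqref{eqn:wbounds}, the functions $p,\delta w^3,r_1,r_2$ are bounded in $L^1$, while $p,r,r_x,w^2,w^3$ are bounded in $L^2$.

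For $L\ge1$, let $\varpi(x)=e^{-x^2/L^2}$ and $\Theta(x)=\int_0^x\varpi$. The functional
\[\mathcal I=\iint\Theta(x-y)\,w^2(x)\,(p+4\delta w^3)(y)\,\d x\,\d y\]
satisfies $|\mathcal I|\le CL\delta^{-2}$ and
\[\partial_t\mathcal I=\langle w^2,\varpi*J_2\rangle-\langle J_1,\varpi*(p+4\delta w^3)\rangle.\]
We have $\|\varpi\|_{L^1}\le CL$, $\|\varpi'\|_{L^2}\le CL^{-1/2}$ and $\|\varpi''\|_{L^1}\le C/L$. Young's inequality thus gives
\begin{align*}
\langle w^2,\varpi*J_2\rangle&=\langle w^2,\varpi*(3A^2+6r^2+w^6)\rangle+O(L^{-1/2}+\delta L),\\
\langle J_1,\varpi*(p+4\delta w^3)\rangle&=3\langle wA,\varpi*(wA)\rangle+4\langle p,\varpi'*r\rangle+3\langle r,\varpi''*r\rangle+O(\delta L)\\
&=3\langle wA,\varpi*(wA)\rangle+O(L^{-1/2}+\delta L).
\end{align*}
The terms containing $A$ combine into a square:
\[\langle w^2,\varpi*A^2\rangle-\langle wA,\varpi*(wA)\rangle=\tfrac12\iint\varpi(x-y)\big(w(x)A(y)-w(y)A(x)\big)^2\d x\,\d y\ge0.\]
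Since $w$ is uniformly bounded and Lipschitz, we have $|w|\ge\frac12\|w\|_{L^\infty}$ on an interval of length $\|w\|_{L^\infty}/C\le1$. Hence $\langle w^2,\varpi*w^6\rangle\ge\|w\|_{L^\infty}^{10}/C$. Choosing $L=\delta^{-2/3}$, we conclude that
\[\partial_t\mathcal I\ge C^{-1}\|w\|_{L^\infty}^{10}-C\delta^{1/3},\qquad|\mathcal I|\le C\delta^{-8/3}.\]
Finally, $\|w_x\|_{L^\infty}\le C\|w\|_{L^\infty}^{1/3}\|w_{xx}\|_{L^2}^{2/3}$ implies $\|V\|_{L^\infty}\le C\|w\|_{L^\infty}^{1/3}$. An integration in time completes the proof.
\end{proof}

\begin{lemma}\label{lem:one}
As $t_0\to\infty$, we have $t_0^{-1}\int_0^{t_0}\Delta(\Phi_tU)\,\d t\to0$, uniformly over all $U\in\B_R$ with $\Gamma[U]=0$.
\end{lemma}
\begin{proof}
Put $\delta=t_0^{-1/3}$. By continuity of the flow and the min-max principle, it suffices to prove a uniform bound for Schwartz solutions $u$ that start in $\B_{R+1}$ and have at most one eigenvalue below $-\delta^2/4$. If there is no such eigenvalue, then Lemma \ref{lem:morawetz} applies directly.

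Otherwise, let $-\kappa^2$ be the lowest eigenvalue and put $w=\partial_x\psi_1/\psi_1$. Then $V=-u/3$ and its Darboux transform $\tilde V$ are given by
\[V=w_x+w^2-\kappa^2,\qquad\tilde V=-w_x+w^2-\kappa^2.\]
The function $\tilde V$ is Schwartz, and $-\partial_x^2+\tilde V$ has the same eigenvalues as $H_u$, except for $-\kappa^2$; see \cite[Section 3]{DT}. The Lax equation gives $w_t=-w_{xxx}+6(w^2-\kappa^2)w_x$. This equation is invariant under $w\mapsto-w$, so $-3\tilde V$ is again a KdV solution. The function $w$ runs from $\kappa$ to $-\kappa$ and satisfies $w^2\le\kappa^2+\|V\|_{L^\infty}$. Moreover,
\[\|\tilde V\|_{L^2}^2=\|V\|_{L^2}^2-\tfrac{16}3\kappa^3,\qquad\tilde V_x=-V_x+2w(V-\tilde V).\]
Thus $\|\tilde V(t)\|_{H^1}\le C_R$, and Lemma \ref{lem:morawetz} applies to $-3\tilde V$.

It remains to see that $\Delta(u)$ is uniformly small when $\|\tilde V\|_{L^\infty}$ is small. Consider a bounded sequence $u_n$ with $\|\tilde V_n\|_{L^\infty}\to0$. After arbitrary translations and along a subsequence, $w_n$ converges in $C^1_{\rm loc}$ to a bounded solution of $w_x=w^2-\kappa^2$ with $\kappa\ge0$. Such a solution is constant or equals $-\kappa\tanh(\kappa(x-x_0))$. Hence $u_n=-3\tilde V_n-6\partial_xw_n$ converges locally to an element of $\mathcal S$. By \eqref{eqn:Deltaprofiles}, this means that $\Delta(u_n)\to0$.
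\end{proof}

We now combine these lemmas to treat arbitrary data and approximate solutions.

\begin{lemma}\label{lem:uniform}
For all $R,\eta>0$, there exist $t_1,\gamma>0$ such that every path $u:[0,t_1]\to\B_R$ with defect at most $\gamma$ satisfies $t_1^{-1}\int_0^{t_1}\Delta(u(t))\,\d t\le5\eta$.
\end{lemma}
\begin{proof}
KdV orbits that start in $\B_R$ stay in some ball $\B_{R'}$. By the conservation laws and interpolation, we can pick $N$ so large that $\sup_t\|\Phi_tU\|_{L^\infty}\le\eta$ whenever $U\in\B_{R'}$ and $\|U\|_{L^2}^2\le R'^2/N$. We then pick $t_0$ so large that the averages in Lemma \ref{lem:one} are at most $\eta/N$ on $\B_{R'}$. We claim that there is a $\gamma_0>0$ such that
\begin{align}\label{eqn:claim}
u\in\B_{R'},\quad\Gamma[u]\le\gamma_0\quad\Longrightarrow\quad\frac1{t_0}\int_0^{t_0}\Delta(\Phi_tu)\,\d t\le3\eta.
\end{align}
If not, there are counterexamples $u_n$ with $\Gamma[u_n]\to0$. Passing to a subsequence, we obtain profiles $U^i$, which we order by decreasing $L^2$-norm. They satisfy $\Gamma[U^i]=0$. By Lemma \ref{lem:weak}, every nonzero weak limit point of translates of $\Phi_tu_n$ is a translate of some $\Phi_tU^i$. Hence
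\[\limsup_{n\to\infty}\Delta(\Phi_tu_n)\le\sup_i\Delta(\Phi_tU^i)\le\eta+\sum_{i\le N}\Delta(\Phi_tU^i).\]
The average of the right-hand side over $[0,t_0]$ is at most $2\eta$. Fatou's lemma gives a contradiction, which proves \eqref{eqn:claim}.

For $u\in\B_R$, Lemma \ref{lem:separate} shows that $\Gamma[\Phi_su]\le\gamma_0$ outside a set of times $s$ of measure $C_R/\gamma_0$. Applying \eqref{eqn:claim} to $\Phi_su$ and averaging over $s\in[0,t_1]$, we find
\[\frac1{t_1}\int_0^{t_1}\Delta(\Phi_tu)\,\d t\le3\eta+\frac{C_R}{t_1}\big(\gamma_0^{-1}+t_0\big)\le4\eta\]
for a sufficiently large $t_1$, which we now fix.

Finally, let $u_n$ be paths in $\B_R$ whose defects tend to zero. Applying Lemma \ref{lem:weak} to arbitrary translates of $u_n(t)$ and of $\Phi_tu_n(0)$, we obtain $\|u_n(t)-\Phi_tu_n(0)\|_{L^\infty}\to0$ for every $t$. By dominated convergence, the average of $\Delta(u_n(t))$ is at most $5\eta$ for large $n$. This proves the existence of $\gamma$.
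\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:average}]
Fix $R$ and $\eta$, take $t_1$ and $\gamma$ from Lemma \ref{lem:uniform}, and divide $[0,T/\epsilon]$ into windows of length $t_1$ and one shorter interval. Let $\mathcal A$ be the event that $u$ stays in $\B_R$. On each window, Doob's inequality for the stopped stochastic integral shows that
\[\mathbb P\big[\mathcal A\text{ holds and the defect exceeds }\gamma\big]\le C_R\,\gamma^{-2}(\epsilon t_1+\epsilon^2t_1^2).\]
As $\Delta$ is bounded on $\B_R$, it follows that
\[\limsup_{\epsilon\downarrow0}\E\Big[1_{\mathcal A}\int_0^T\Delta(u^\epsilon(\tau))\,\d\tau\Big]\le5\eta T.\]
We let $\eta\downarrow0$, and then let $R\to\infty$ using Lemma \ref{lem:apriori}.
\end{proof}

\section{Diffusion limit}\label{sec:diffusion}

We now pass to the limit in Proposition \ref{prop:ito}. Write $\mu^\epsilon_\tau=\mu^\epsilon[u^\epsilon(\tau)]$ and $X^\epsilon_{\theta,z}=\int\theta_\epsilon e_z[u^\epsilon]\,\d x$. Here $\theta$ runs through a countable $C^1$-dense set of real functions in $C_c^\infty(\R)$, and $z$ through a countable dense subset of $\mathbb C\setminus\R$ that is closed under conjugation.

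The coefficients in \eqref{eqn:ito} and \eqref{eqn:bracket} are bounded on $\B_R$, and $6\langle\mu^\epsilon_\tau,c^{3/2}\rangle\le\|u^\epsilon(\tau)\|_{L^2}^2$. By Lemma \ref{lem:apriori}, the processes $\mu^\epsilon$, $\nu^\epsilon$ and $X^\epsilon_{\theta,z}$ are therefore tight, where we use the vague topology for $\mu^\epsilon$. We pass to a subsequence and apply the extended Skorokhod coupling \cite[Corollary 6.12]{Kallenberg}. Using Proposition \ref{prop:average} and a further subsequence, we arrive at the following setting.
\begin{itemize}
\item[\textbf{S2}] \textit{Almost surely, $\sup_{\epsilon,\tau}\|u^\epsilon(\tau)\|_{H^1}<\infty$, the processes $\mu^\epsilon,\nu^\epsilon,X^\epsilon_{\theta,z}$ converge uniformly on $[0,T]$ to continuous processes $\mu,\nu,X_{\theta,z}$, and $\Delta(u^\epsilon(\tau))\to0$ for almost every $\tau$.}
\end{itemize}
In particular, $\mu_0=\sum_j\delta_{(c_j[u_*],0)}$. Almost surely, the quantity $\langle\mu_\tau,c^{3/2}\rangle$ and the values of $c$ in the support of $\mu_\tau$ are bounded uniformly in $\tau$.

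\begin{proposition}\label{prop:diffusion}
Assuming S2, the process $\mu$ has the same law as $\sum_j\delta_{(\cc_j,\yy_j)}$, where the $(\cc_j,\yy_j)$ are the independent diffusions \eqref{eqn:sde}.
\end{proposition}

The generator of \eqref{eqn:sde} is
\[\mathcal L=c\,\partial_y+\big(\tfrac43fc+b\big)\partial_c+\tfrac12a^2\partial_c^2.\]
Let $\mathcal D$ be the class of functions $\varphi(\tau,c,y)$ for which $\varphi$, $\varphi_\tau$, $\varphi_y$, $c\varphi_c$ and $c^2\varphi_{cc}$ are continuous and, for bounded $c$, of size $O(c^{3/2})$ uniformly in $(\tau,y)$. We prepare the proof with two lemmas.

\begin{lemma}\label{lem:mp}
Assuming S2, for every $\varphi\in\mathcal D$ the process
\[M^\varphi_\tau=\langle\mu_\tau,\varphi(\tau)\rangle-\langle\mu_0,\varphi(0)\rangle-\int_0^\tau\langle\mu_s,(\partial_s+\mathcal L)\varphi\rangle\,\d s\]
is a continuous local martingale, and $\d[M^\varphi,M^{\tilde\varphi}]=\langle\mu_\tau,a^2\varphi_c\tilde\varphi_c\rangle\,\d\tau$.
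\end{lemma}
\begin{proof}
First let $\varphi=F(c)\theta(y)$ with $F$ and $\theta$ smooth and compactly supported. We take $e=\rho_F$ in Proposition \ref{prop:ito}. By item 2 of Lemma \ref{lem:additive}, the drift converges boundedly to $\langle\mu_\tau,\mathcal L\varphi\rangle$ for almost every $\tau$. In the same way, the rate of covariation converges to $\langle\mu_\tau,a^2\varphi_c\tilde\varphi_c\rangle$. Hence the local martingales and their covariations converge uniformly, almost surely. Limits of continuous local martingales, taken jointly with other adapted continuous processes, are local martingales in the filtration generated by all the limits \cite[Proposition IX.1.17]{JS}. Applying this to $M^\epsilon$ and to $M^\epsilon\tilde M^\epsilon-[M^\epsilon,\tilde M^\epsilon]$ gives the claim for products.

By linearity and approximation, the claim extends to all $\varphi\in\mathcal D$ with compact support in $(c,y)$. In general, we multiply $\varphi$ by cutoffs in $\log c$ and $y$ that tend to one and have uniformly bounded derivatives. The drifts and covariations converge by dominated convergence, due to the bound on $\langle\mu_\tau,c^{3/2}\rangle$. The local martingales then converge uniformly in probability.
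\end{proof}

\begin{lemma}\label{lem:backward}
The solutions of \eqref{eqn:sde} are global with $\cc_j>0$, and $\sum_j\sup_{\tau\le T}\cc_j(\tau)^{3/2}<\infty$ almost surely. For $\tau_1\le T$ and $U_1\in C_c^\infty((0,\infty)\times\R)$, the function
\[U(\tau,c,y)=\E\big[U_1(\cc(\tau_1),\yy(\tau_1))\,\big|\,(\cc,\yy)(\tau)=(c,y)\big],\qquad\tau\le\tau_1,\]
belongs to $\mathcal D$ and satisfies $(\partial_\tau+\mathcal L)U=0$.
\end{lemma}
\begin{proof}
We can write $b(c)/c=\iint q(x-x')\,c\,p(\sqrt c\,x,\sqrt c\,x')\,\d x\,\d x'$, where $(x\partial_x+x'\partial_{x'})^lp$ is integrable for every $l\ge0$. Furthermore, $a(c)/c>0$ is the norm in $L^2(\qq\,\d\xi)$ of
\[\xi\mapsto\tfrac29\int\phi_1^2(x)\cos(\xi x/\sqrt c)\,\d x.\]
Hence $\log\cc$ can be realized as the solution of an SDE, driven by a cylindrical Wiener process on $L^2(\qq\,\d\xi)$, whose coefficients are bounded together with all their derivatives in $\log c$. Therefore $\E\sup_\tau\cc^l\le C_lc^l$ for all $l>0$, which gives the first statement by \eqref{eqn:split}. In addition, the derivatives of $\log\cc$ with respect to its initial value have bounded moments of all orders.

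Since $\yy(\tau_1)=y+\int_\tau^{\tau_1}\cc\,\d s$, we may differentiate $U$ under the expectation. For bounded $c$, the Cauchy--Schwarz inequality bounds $U$ and its derivatives in $(\log c,y)$ by
\[C\,\mathbb P\big[(\cc,\yy)(\tau_1)\in\operatorname{supp}U_1\big]^{1/2}\le C\,\E[\cc(\tau_1)^3]^{1/2}\le Cc^{3/2}.\]
The Markov property and It\^o's formula now give the backward equation, which also bounds $U_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diffusion}]
We follow the duality argument of \cite{KLR}. Pick $\tau_1\le T$ and $0\le\varphi_1\in C_c^\infty((0,\infty)\times\R)$. Let $U$ be as in Lemma \ref{lem:backward} with $U_1=1-e^{-\varphi_1}$. Then $\sup U<1$, and $\varphi=-\log(1-U)\ge0$ is an element of $\mathcal D$ that satisfies
\[(\partial_\tau+\mathcal L)\varphi=\tfrac12a^2\varphi_c^2.\]
By Lemma \ref{lem:mp} and It\^o's formula, $e^{-\langle\mu_\tau,\varphi(\tau)\rangle}$ is a bounded local martingale. Hence
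\[\E\big[e^{-\langle\mu_{\tau_1},\varphi_1\rangle}\,\big|\,\mu_s,\ s\le\tau\big]=e^{-\langle\mu_\tau,\varphi(\tau)\rangle}.\]
If $\mu_\tau=\sum_j\delta_{(c_j,y_j)}$, then the right-hand side equals $\prod_j(1-U(\tau,c_j,y_j))$. This is the Laplace functional of independent diffusions started from these points, and Laplace functionals determine the law of a random measure. Starting from $\mu_0$, we identify all finite-dimensional distributions by induction. Both processes are continuous, so their laws agree.
\end{proof}

After enlarging the probability space, we may assume from now on that $\mu_\tau=\sum_j\delta_{(\cc_j(\tau),\yy_j(\tau))}$.

\section{Radiation transport}\label{sec:transport}

Let $\mathcal T_{\tau,s}$ be the push-forward under $(y,\xi)\mapsto(y-3\xi^2(\tau-s),\xi)$, multiplied by $e^{2\int_s^\tau f}$. We interpret \eqref{eqn:kinetic} in the mild form
\begin{align}\label{eqn:mild}
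\nn_\tau=\mathcal T_{\tau,0}\nn_0+\int_0^\tau\mathcal T_{\tau,s}\Big(\qq*_\xi\nn_s+\sum_j\delta_{\yy_j(s)}\otimes\Sigma_{\cc_j(s)}\Big)\d s.
\end{align}
The function $e^{-i\xi x}\chi_c$ is a quadratic polynomial in $\tanh(\sqrt c\,x/2)$ with bounded coefficients. Plancherel's theorem thus gives $\int\Sigma_c\,\d\xi\le Cc^{3/2}$, and the source term has bounded mass by Lemma \ref{lem:backward}. Picard iteration shows that \eqref{eqn:mild} has a unique solution among signed measures of bounded total variation. This solution is nonnegative and weakly continuous.

\begin{proposition}\label{prop:transport}
Assuming S2, item 4 of Theorem \ref{thm:main} holds almost surely. Moreover,
\begin{align}\label{eqn:nu}
\nu_\tau=6\sum_j\cc_j(\tau)^{3/2}\delta_{\yy_j(\tau)}+\nn_\tau(\,\cdot\times\R),\qquad0\le\tau\le T,
\end{align}
and the last measure has no atoms if $\tau>0$.
\end{proposition}
\begin{proof}
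Fix a time $\tau$ at which $\Delta(u^\epsilon(\tau))\to0$. Since $u^\epsilon(\tau)$ is real and bounded in $H^1$, every subsequence has a further subsequence with a Wigner measure \cite{LP}. This is a measure $\mathsf w_\tau\ge0$ on $\R^2$, even in $\xi$, with $\langle\mathsf w_\tau,1+\xi^2\rangle\le\sup_\epsilon\|u^\epsilon(\tau)\|_{H^1}^2$ and
\[\langle\theta_\epsilon u^\epsilon(\tau),h(D)u^\epsilon(\tau)\rangle\to\langle\mathsf w_\tau,\theta h\rangle,\qquad\theta\in C_c,\quad h\in C_b.\]
Using the unitary Fourier transform, we define the signed measure
\[\tilde\nn_\tau=\mathsf w_\tau-\sum_j\delta_{\yy_j(\tau)}\otimes|\hat\phi_{\cc_j(\tau)}|^2.\]
For a density $e$ with symbol $h$ and soliton value $E$, item 2 of Lemma \ref{lem:additive} now reads
\begin{align}\label{eqn:closure}
\int\theta_\epsilon e[u^\epsilon(\tau)]\,\d x\to\langle\tilde\nn_\tau,\theta h\rangle+\langle\mu_\tau,\theta E\rangle.
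\end{align}
In particular,
\begin{align}\label{eqn:X}
\langle\tilde\nn_\tau,\theta h_z\rangle=X_{\theta,z}(\tau)-\langle\mu_\tau,\theta E_z\rangle.
\end{align}
By Lemma \ref{lem:trace}, these identities determine $\tilde\nn_\tau$. Hence no further subsequence is needed, and $\tilde\nn_\tau$ is measurable in $\tau$.

We use \eqref{eqn:closure} to pass to the limit in Proposition \ref{prop:ito} with $e=e_z$, as in the proof of Lemma \ref{lem:mp}. Writing $\mathcal K=-3\xi^2\partial_y+2f+\qq*_\xi$, we find
\[\d X_{\theta,z}=\Big(\langle\tilde\nn_\tau,\mathcal K(\theta h_z)\rangle+\langle\mu_\tau,\mathcal L(\theta E_z)\rangle+\sum_j\theta(\yy_j)\langle\Sigma_{\cc_j},h_z\rangle\Big)\d\tau+\d M.\]
The local martingale $M$ satisfies
\[\d[M,\overline M]=\langle\mu_\tau,a^2|\theta E_z'|^2\rangle\,\d\tau,\qquad\d[M,M^\varphi]=\langle\mu_\tau,a^2\theta E_z'\varphi_c\rangle\,\d\tau.\]
The second identity holds first for products $\varphi$, and then for all $\varphi\in\mathcal D$ by the approximation used in Lemma \ref{lem:mp}. Since $\theta E_z\in\mathcal D$, the real and imaginary parts of $M-M^{\theta E_z}$ have zero quadratic variation. Thus $M=M^{\theta E_z}$, and the martingale parts cancel in \eqref{eqn:X}. By \eqref{eqn:trace}, the right-hand side of \eqref{eqn:X} equals $\langle\nn_0,\theta h_z\rangle$ at $\tau=0$. For almost every $\tau$ and $h=h_z$, we conclude that
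\[\langle\tilde\nn_\tau,\theta h\rangle=\langle\nn_0,\theta h\rangle+\int_0^\tau\langle\tilde\nn_s,\mathcal K(\theta h)\rangle+\sum_j\theta(\yy_j(s))\langle\Sigma_{\cc_j(s)},h\rangle\,\d s.\]
The measures $(1+\xi^2)|\tilde\nn_s|$ have bounded mass, so this extends to all even $h\in C_0$. For odd $h$, every term vanishes. Hence $\tilde\nn$ is a distributional solution of \eqref{eqn:kinetic}. Integration along characteristics gives \eqref{eqn:mild}, and therefore $\tilde\nn_\tau=\nn_\tau$ for almost every $\tau$.

Taking $h\equiv1$ gives \eqref{eqn:nu} for almost every $\tau$. Both sides are weakly continuous, so it holds for all $\tau$. Together with S2, this completes item 4.

Finally, each measure on which $\mathcal T$ acts in \eqref{eqn:mild} has the form $p(y,\xi)\,\lambda(\d y)\,\d\xi$. For given $y$, $y_*$ and $s<\tau$, the equation $y-3\xi^2(\tau-s)=y_*$ has at most two solutions $\xi$. Hence $\nn_\tau(\{y_*\}\times\R)=0$ for all $y_*$ and all $\tau>0$.
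\end{proof}

\section{Proof of main result}\label{sec:proof}

It remains to convert \eqref{eqn:nu}, which holds at every time, into information about profiles.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in the setting S2 and fix an outcome for which the conclusions of Sections \ref{sec:diffusion} and \ref{sec:transport} hold. Item 4 is part of Proposition \ref{prop:transport}. Proposition \ref{prop:diffusion} gives item 1 for compactly supported $\theta$. By S2, the measures $\nu^\epsilon_\tau$ form a tight family on $\R$. Since $|\rho_F[u]|\le C\omega*u^2$ on balls, item 1 extends to all $\theta\in C_b$.

For item 2, consider any $\epsilon_n\to0$ in our subsequence and any $\tau_n\to\tau$, where $\tau>0$ or $\nn[u_*]=0$. Passing to a subsequence, we may assume that $u_n=u^{\epsilon_n}(\tau_n)$ has profiles $U^i$ and that $\epsilon_nx_n^i\to y^i$. Tightness of the energy distributions shows that all $y^i$ are finite. Item 1 of Lemma \ref{lem:additive} and the convergence $\nu^{\epsilon_n}_{\tau_n}\to\nu_\tau$ give
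\begin{align}\label{eqn:match}
\sum_j\delta_{(\cc_j(\tau),\yy_j(\tau))}=\sum_i\sum_j\delta_{(c_j[U^i],y^i)},\qquad\nu_\tau\ge\sum_i\|U^i\|_{L^2}^2\,\delta_{y^i}.
\end{align}
By Proposition \ref{prop:transport}, the atoms of $\nu_\tau$ have total mass $6\sum_j\cc_j(\tau)^{3/2}$. Therefore
\[\sum_i\Big(\|U^i\|_{L^2}^2-6\sum_jc_j[U^i]^{3/2}\Big)\le0.\]
By Lemma \ref{lem:trace}, the $i$-th term is at least $\|v[U^i]\|_{L^2}^2$. Hence $v[U^i]=0$ for all $i$. Since $v$ is a density, it follows that $v[u_n](x_n)\to0$ for every sequence of points $x_n$. This means that $\|v[u_n]\|_{L^\infty}\to0$, and item 2 follows.

For item 3, we take $\tau_n=\tau$, where $\Delta(u^\epsilon(\tau))\to0$. All profiles are then solitons, and \eqref{eqn:match} matches them one-to-one with the pairs $(\cc_j(\tau),\yy_j(\tau))$. By Lemma \ref{lem:profiles}, the infimum of the expression in item 3 over all finite index sets and points tends to zero along the subsequence. Since we started from an arbitrary subsequence, item 3 follows.
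\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:single}]
We have $\nn[\phi_{c_*}]=0$, and \eqref{eqn:sde} consists of one diffusion. Consider $u_n=u^{\epsilon_n}(\tau_n)$ as above, with $\tau_n\to\tau\in[0,T]$. A nonzero profile with $v[U^i]=0$ must have a negative eigenvalue. By \eqref{eqn:match}, there is thus exactly one profile, and it has the form $U^1=6\sqrt c\,\psi^2$ with $c=\cc_1(\tau)$. The eigenvalue equation becomes $\psi_{xx}=\frac c4\psi-2\sqrt c\,\psi^3$, so $U^1=\phi_c$ after a shift of $x_n^1$. Consequently,
\[\|u_n(\cdot+x_n^1)-\phi_c\|_{L^\infty}\to0,\qquad c_1[u_n]\to c,\qquad\epsilon_nx_n^1\to\yy_1(\tau).\]
The probability densities $\psi_1[u_n]^2(\cdot+x_n^1)$ converge to $\phi_c/(6\sqrt c)$, so their medians converge to zero. All assertions therefore hold almost surely and uniformly in $\tau$ along the subsequence of S2. The original sequence $\epsilon\downarrow0$ was arbitrary, which gives the corollary.
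\end{proof}

\appendix

\section{Trace formulas}\label{app:trace}

We recall some classical facts from \cite{ZF,DT}. Let $V=-u/3$ be real, bounded and rapidly decaying. Let $\mathsf t$ be its transmission coefficient, and put
\[\kappa_j=\tfrac12\sqrt{c_j[u]},\qquad\nn[u](\xi)=-\tfrac9\pi\,\xi^2\log|\mathsf t(\xi/2)|\ge0.\]
With this definition, \eqref{eqn:split} is the Zakharov--Faddeev trace formula for $\int V^2$. The Poisson--Jensen formula for $\mathsf t$, combined with the trace formula for $\int V$, gives
\begin{align}\label{eqn:PJ}
\int V\,\d x+2k\log\mathsf t(ik)=\sum_j\Big(2k\log\frac{k+\kappa_j}{k-\kappa_j}-4\kappa_j\Big)+\frac19\int\frac{\nn[u](\xi)}{\xi^2+4k^2}\,\d\xi
\end{align}
for $k>\kappa_1$. Since $1/\mathsf t(ik)=\det(1+G_0V)$, we have
\[\int e_z\,\d x=9\,\partial_z\Big(\frac1{2k}\int V\,\d x+\log\mathsf t(ik)\Big).\]
Inserting \eqref{eqn:PJ} and continuing analytically proves \eqref{eqn:trace} for such potentials.

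The function $w$ in Lemma \ref{lem:morawetz} satisfies $\int w\,\d x=-\log\mathsf t(i\delta)$. Hence $\|w\|_{L^2}^2=\int V-2\delta w\,\d x$ is the left-hand side of \eqref{eqn:PJ} at $k=\delta$. As $\kappa_j\le\delta/2$, the $j$-th summand is at most $16\kappa_j^3/(9\delta^2)$. By \eqref{eqn:split}, we obtain
\begin{align}\label{eqn:wbound}
\|w\|_{L^2}^2\le\|V\|_{L^2}^2/(3\delta^2).
\end{align}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Suppose that a finite even measure $\lambda$ annihilates all $h_z$. Then $k^{-1}\int(\xi^2-4z)^{-1}\d\lambda$ is locally constant in $z$ and decays at infinity. It therefore vanishes, and Stieltjes inversion gives $\lambda=0$. This proves the density statement and the uniqueness of $\nn[u]$.

On real $L^2$, we consider the functional
\[\mathcal Z(u)=6\sum_jc_j[u]^{3/2}=\sup\ 6\sum_j\big(-4\langle\varphi_j,H_u\varphi_j\rangle\big)_+^{3/2},\]
where the supremum runs over finite orthonormal families in $H^1$. It is convex and lower semicontinuous. The Lieb--Thirring bound $\mathcal Z(u)\le\|u\|_{L^2}^2$, which follows from \eqref{eqn:split} for decaying potentials, thus holds on all of $L^2$. As a locally bounded convex function, $\mathcal Z$ is continuous.

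As in \cite{DK}, we approximate $u$ by $u_L=u1_{[-L,L]}$. Each $c_j[u_L]$ converges, and so does $\mathcal Z(u_L)$. Hence the sequences $(c_j[u_L]^{3/2})_j$ converge in $\ell^1$. To treat the radiation, write $|\mathsf t|^{-1}=\cosh d$ with $d\ge0$. Then $e^d$ is the norm of the transfer matrix, so $d$ is subadditive for potentials on consecutive intervals. Since $\cosh(d_1+d_2)\le\cosh^2d_1\cosh^2d_2$, we have
\[\nn[u_{L'}]\le4\big(\nn[u_L]+\nn[u1_{[-L',-L]}]+\nn[u1_{[L,L']}]\big),\qquad L'>L.\]
The last two spectra have a combined integral of at most $\int_{|x|>L}u^2\,\d x$. The sequence $(\nn[u_L])_{L\in\mathbb N}$ is therefore uniformly integrable and tight, and it has a weak limit point $\nn[u]$ in $L^1$. Both \eqref{eqn:split} and \eqref{eqn:trace} pass to the limit.

Finally, put $u^N=6\sum_{j\le N}\sqrt{c_j}\,\psi_j^2$, and test the supremum for $\mathcal Z(u^N)$ with $\psi_1,\dots,\psi_N$. By convexity of $c\mapsto c_+^{3/2}$, we find
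\[\|u^N\|_{L^2}^2\ge6\sum_{j\le N}\big(c_j+\tfrac43\langle u^N-u,\psi_j^2\rangle\big)_+^{3/2}\ge6\sum_{j\le N}c_j^{3/2}+2\langle u^N-u,u^N\rangle.\]
This is equivalent to $\|u-u^N\|_{L^2}^2\le\|u\|_{L^2}^2-6\sum_{j\le N}c_j^{3/2}$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:expansion}]
For $e=\rho_F$, the left-hand side of \eqref{eqn:expansion} equals $F(c(s))$ for small $s$. For $e=e_z$, we use \eqref{eqn:trace}. Let $\psi_\pm(x,p)\sim e^{\pm ipx}$ be the Jost solutions, and put $\kappa=\sqrt c/2$. At $s=0$, we have
\[\mathsf t(p)=\frac{p+i\kappa}{p-i\kappa},\qquad\psi_+(x,p)^2=\chi_c(x,2p),\qquad\mathsf t(p)\psi_-(x,p)=\psi_+(x,-p)\quad(p\in\R).\]
The Volterra estimates of \cite[Section 2]{DT} show that $2ip/\mathsf t(p)$ changes by $O(s)$, uniformly in $\operatorname{Im}p\ge0$. Its zeros include the points $i\kappa_j$. Hence $\kappa_j=O(s)$ for $j\ge2$. The number of these eigenvalues is bounded by Bargmann's inequality, so they contribute $O(s^3)$ to \eqref{eqn:trace}.

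For real $p$, the Wronskian of $\psi_-(\cdot,p)$ and $\psi_+(\cdot,-p)$ has squared modulus $4p^2(|\mathsf t|^{-2}-1)$ and vanishes at $s=0$. Its first variation and the same Volterra estimates give, uniformly in $p$,
\[4p^2\big(|\mathsf t(p)|^{-2}-1\big)=\tfrac19s^2\big|\langle\zeta,\chi_c(\cdot,2p)\rangle\big|^2+O(s^3).\]
Thus $s^{-2}\nn[\phi_c+s\zeta]$ is bounded and converges to $\frac1{2\pi}|\langle\zeta,\chi_c(\cdot,\xi)\rangle|^2$ for $\xi\ne0$. Since $h_z$ is integrable, \eqref{eqn:expansion} follows.

For \eqref{eqn:cexpansion}, let $\psi^2=\phi_c/(6\sqrt c)$ and $\zeta_0=\zeta-\langle\zeta,\psi^2\rangle$. Perturbation theory for a simple eigenvalue gives
\[c(s)=c+\tfrac43s\langle\zeta,\psi^2\rangle+\tfrac49s^2\big\langle\zeta_0\psi,(H_{\phi_c}+\kappa^2)^{-1}\zeta_0\psi\big\rangle+O(s^3).\]
We have $(H_{\phi_c}+\kappa^2)(\psi\varphi)=-\psi^{-1}(\psi^2\varphi_x)_x$. Writing $\Psi(y)=\int_{-\infty}^y\psi^2$, the last inner product therefore equals
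\[\int\psi^{-2}(y)\Big(\int\big(1_{x<y}-\Psi(y)\big)\zeta(x)\psi^2(x)\,\d x\Big)^2\d y.\]
The functions $\Psi^2/\psi^2$, $\Psi(1-\Psi)/\psi^2$ and $(1-\Psi)^2/\psi^2$ are equal to $e^{\sqrt c\,y}/\sqrt c$, $1/\sqrt c$ and $e^{-\sqrt c\,y}/\sqrt c$, respectively. Expanding the square and integrating over $y$ produces the kernel $K_c(x,x')/c$, which gives \eqref{eqn:cexpansion}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{dBD07} A. de Bouard and A. Debussche. The Korteweg-de Vries equation with multiplicative homogeneous noise. In \emph{Stochastic Differential Equations: Theory and Applications}, 113--133. World Scientific, 2007.
\bibitem{dBD09} A. de Bouard and A. Debussche. Soliton dynamics for the Korteweg-de Vries equation with multiplicative homogeneous noise. \emph{Electron. J. Probab.} 14:1727--1744, 2009.
\bibitem{Davies} E.B. Davies. \emph{Spectral Theory and Differential Operators}. Cambridge University Press, 1995.
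\bibitem{DK} P. Deift and R. Killip. On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials. \emph{Comm. Math. Phys.} 203:341--347, 1999.
\bibitem{DT} P. Deift and E. Trubowitz. Inverse scattering on the line. \emph{Comm. Pure Appl. Math.} 32:121--251, 1979.
\bibitem{Dodson} B. Dodson. Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation. \emph{Ann. PDE} 3:5, 2017.
\bibitem{ES} W. Eckhaus and P. Schuur. The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions. \emph{Math. Methods Appl. Sci.} 5:97--116, 1983.
\bibitem{Garnier} J. Garnier. Long-time dynamics of Korteweg-de Vries solitons driven by random perturbations. \emph{J. Stat. Phys.} 105:789--833, 2001.
\bibitem{Gerard} P. G\'erard. Description du d\'efaut de compacit\'e de l'injection de Sobolev. \emph{ESAIM Control Optim. Calc. Var.} 3:213--233, 1998.
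\bibitem{HK} T. Hmidi and S. Keraani. Blowup theory for the critical nonlinear Schr\"odinger equations revisited. \emph{Int. Math. Res. Not.} 2005:2815--2828.
\bibitem{HZ} J. Holmer and K.Z. Zhang. A closed speed--position SDE for KdV solitons under multiplicative noise. arXiv:2611.37818, 2026.
\bibitem{JS} J. Jacod and A.N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, 2003.
\bibitem{Kallenberg} O. Kallenberg. \emph{Foundations of Modern Probability}, 2nd ed. Springer, 2002.
\bibitem{KM} V.I. Karpman and E.M. Maslov. Perturbation theory for solitons. \emph{Sov. Phys. JETP} 46:281--291, 1977.
\bibitem{KPV} C.E. Kenig, G. Ponce and L. Vega. Well-posedness of the initial value problem for the Korteweg-de Vries equation. \emph{J. Amer. Math. Soc.} 4:323--347, 1991.
\bibitem{KV} R. Killip and M. Vi\c san. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math.} 190:249--305, 2019.
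\bibitem{KLR} V. Konarovskyi, T. Lehmann and M.-K. von Renesse. Dean-Kawasaki dynamics: ill-posedness vs. triviality. \emph{Electron. Commun. Probab.} 24:8, 2019.
\bibitem{KP} S.B. Kuksin and A.L. Piatnitski. Khasminskii--Whitham averaging for randomly perturbed KdV equation. \emph{J. Math. Pures Appl.} 89:400--428, 2008.
\bibitem{LP} P.-L. Lions and T. Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana} 9:553--618, 1993.
\bibitem{MV} F. Merle and L. Vega. $L^2$ stability of solitons for KdV equation. \emph{Int. Math. Res. Not.} 2003:735--753.
\bibitem{MGK} R.M. Miura, C.S. Gardner and M.D. Kruskal. Korteweg-de Vries equation and generalizations II. \emph{J. Math. Phys.} 9:1204--1209, 1968.
\bibitem{PW} R.L. Pego and M.I. Weinstein. Asymptotic stability of solitary waves. \emph{Comm. Math. Phys.} 164:305--349, 1994.
\bibitem{Tao} T. Tao. Two remarks on the generalised Korteweg-de Vries equation. \emph{Discrete Contin. Dyn. Syst.} 18:1--14, 2007.
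\bibitem{WH24} R.W.S. Westdorp and H.J. Hupkes. Long-timescale soliton dynamics in the Korteweg-de Vries equation with multiplicative translation-invariant noise. arXiv:2307.15499, 2023.
\bibitem{WHamp} R.W.S. Westdorp and H.J. Hupkes. Soliton amplification in the Korteweg-de Vries equation by multiplicative forcing. arXiv preprint, 2024.
\bibitem{WHstoch} R.W.S. Westdorp and H.J. Hupkes. Stability of stochastically forced solitons in the Korteweg-de Vries equation. arXiv:2504.17407, 2025.
\bibitem{ZF} V.E. Zakharov and L.D. Faddeev. Korteweg-de Vries equation: a completely integrable Hamiltonian system. \emph{Funct. Anal. Appl.} 5:280--287, 1971.
\bibitem{Zhou} Y. Zhou. Uniqueness of weak solution of the KdV equation. \emph{Int. Math. Res. Not.} 1997:271--283.
\end{thebibliography}

\end{document}
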